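\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\db}{\overline\partial}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A curvature estimate for stable surfaces in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a local form of Micallef's theorem for oriented stable minimal surfaces of bounded area in $\R^4$, and in every four-manifold with nonnegative isotropic curvature. On each connected piece of definite size, one of the two Gauss maps has small energy. There is no restriction on the genus or on the multiplicity. It follows that such pieces are almost calibrated, and that limits of surfaces with bounded area and index are branched minimal surfaces away from finitely many points.
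\end{abstract}

\maketitle

\section{Introduction}

Min-max constructions of minimal hypersurfaces rest on the curvature estimates of Schoen \cite{Schoen} and Schoen--Simon \cite{SS}. In codimension two, the abelian Higgs model produces stationary integral varifolds \cite{PS}, and one would like stability to control their singularities as well. This has been carried out for stable solutions in three-manifolds \cite{BGH}.

In dimension four, stability is well understood for complete objects. Micallef \cite{Micallef} showed that a complete, oriented, parabolic stable minimal surface in $\R^4$ is holomorphic, and parabolicity was recently removed \cite{Complete}. Badran \cite{Badran} proved the diffuse counterpart: stable Higgs fields on $\R^4$ with quadratic energy growth are Bradlow vortices. In each case stability selects a complex structure, compatible with one of the two orientations.

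For hypersurfaces, a classification theorem gives a local estimate by blow-up. Here this argument breaks down, because the blow-ups need not be flat. The curves
\[
w^2=\eps^2(z^n-4^{-n})
\]
minimise area and converge to a double plane in the unit ball as $\eps\to0$, while their curvature concentrates at $n$ points, with $n$ arbitrary. Classification says that a stable surface looks holomorphic at the scale on which its curvature concentrates. It does not compare the orientations selected at different points. In between, the surface may be arbitrarily close to a multiple plane, which is holomorphic for both orientations.

Our main result says that the selection is coherent up to a definite scale. Let $f\colon\Sigma\to M^4$ be a minimal immersion, with $\Sigma$ and $M$ oriented. Let $J_\pm$ be the complex structure along $f$ that rotates the tangent plane by $\pi/2$ and the normal plane by $\pm\pi/2$. The second fundamental form splits orthogonally as $A=A_++A_-$, where $A_\pm$ is $J_\pm$-antilinear, and $|A_\pm|$ is a constant multiple of $|\nabla J_\pm|$. We denote by $\Sigma(x,r)$ the connected component of $f^{-1}(B_r(f(x)))$ containing $x$.

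Following \cite{MM}, $M$ has \emph{nonnegative isotropic curvature} if
\begin{equation}\label{eq:NIC}
K_{13}+K_{14}+K_{23}+K_{24}\geq 2|R_{1234}|
\end{equation}
in every orthonormal frame. Examples are flat manifolds, the standard $\mathbf{CP}^2$ and $\mathbf S^2\times\mathbf S^2$, and all pointwise $1/4$-pinched metrics of positive curvature.

\begin{theorem}\label{thm:main}
Let $M$ be an oriented Riemannian four-manifold satisfying \eqref{eq:NIC}, not necessarily complete. Let $K\subset M$ be compact and let $\Lambda,\delta>0$. There is $r>0$ such that every proper, oriented, stable minimal immersion $f\colon\Sigma\to M$ of area at most $\Lambda$ satisfies
\begin{equation}\label{eq:main}
\min\Big\{\int_{\Sigma(x,r)}|A_+|^2,\ \int_{\Sigma(x,r)}|A_-|^2\Big\}\leq\delta
\qquad\text{whenever }f(x)\in K.
\end{equation}
\end{theorem}

The curves above show that the minimum cannot be replaced by a maximum. Placing one of them next to its mirror image shows that one must pass to connected components.

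Theorem~\ref{thm:main} plays the role of a sheeting theorem, with almost holomorphic curves in place of graphs.

\begin{corollary}\label{cor:cal}
In Theorem~\ref{thm:main}, $r$ can be chosen so that the following also holds. In normal coordinates at $f(x)$ there is a constant orthogonal complex structure whose K\"ahler form $\omega$ satisfies $f^*\omega\geq(1-\delta)\,dA$ everywhere on $\Sigma(x,r)$.
\end{corollary}

Thus a stable surface is symplectic on each piece of definite size, and minimises area there up to a factor close to one. We also obtain compactness without a genus bound.

\begin{corollary}\label{cor:cpt}
Let $M$ be as in Theorem~\ref{thm:main}, and let $V$ be a varifold limit of proper oriented minimal immersions of surfaces with bounded area and Morse index at most $I$. Outside a set of at most $I$ points, $V$ is locally a finite sum of branched minimal surfaces with integer multiplicities.
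\end{corollary}

The closest local results concern area minimisers. Their singularities are isolated \cite{Chang}, and in four-manifolds their branch points are modelled on those of complex curves \cite{MWh}. These results describe a neighbourhood whose size depends on the surface, whereas $r$ in Theorem~\ref{thm:main} does not.

Our results concern the area functional. We do not prove the corresponding estimate for Higgs fields, and we do not remove \eqref{eq:NIC}.

\subsection{Outline of the proof}

We rescale at the first scale where \eqref{eq:main} fails. On every unit piece, one of the two twistor lifts is then a pseudoholomorphic curve of bounded area. Hence each point of curvature concentration has a sign, and points of opposite sign are a definite distance apart. We must show that only one sign occurs.

The varifold limit does not record the signs, and the concentration set may have interior. We therefore replace the surfaces by a \emph{model}: a branched cover of the limit with a discrete set of signed marked points. We prove that the model is stable under variations with holomorphic poles at positive points and antiholomorphic poles at negative points. The corresponding variations of the original surfaces are found by duality. This only requires compactness for holomorphic sections of a line bundle over twistor space, which holds whatever the genus. It gives no control on the $L^2$ norm of the variations, and this is why we need the sign in \eqref{eq:NIC}.

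It remains to show that a stable model has only one sign. As in \cite{Badran}, stability is used through the Cauchy--Schwarz inequality. In the main case the model is a branched cover of a plane. Each negative branch point then carries a meromorphic function with a pole there and zero second variation. We show that such functions span a \emph{parallel} subbundle of the bundle of functions on the fibres. A positive branch point forces this subbundle to identify two sheets, and analytic continuation to the negative point gives a contradiction.

\section{Setting}

Throughout, $\sigma$ denotes a sign, and $\langle\cdot,\cdot\rangle$ is the Hermitian product on the normal bundle $N$, whose complex structure is $J_+$.

\subsection{The second variation}

In an oriented orthonormal tangent frame set $D_\pm\coloneqq\nabla_{e_1}\pm i\nabla_{e_2}$. For a section $s$ of $N$ set
\[
\lambda(s)\coloneqq\operatorname{Im}\langle\nabla s,s\rangle,\qquad
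h_\pm(s)\coloneqq|D_\pm s|^2-|A_\pm|^2|s|^2 .
\]
Writing the curvature of $N$ as $R^N(e_1,e_2)=-i\kappa$, we have
\[
|\nabla s|^2=|D_\pm s|^2\pm\kappa|s|^2\pm *d\lambda(s).
\]
The Ricci equation reads $\kappa=\frac12(|A_-|^2-|A_+|^2)+\rho$, where $|\rho|=|R_{1234}|$ in an adapted frame. Let $\varrho$ be the left-hand side of \eqref{eq:NIC} in this frame. As in \cite{MWo}, we average the second variation of area over $s$ and $is$. The resulting integrand is
\[
|\nabla s|^2-\tfrac12(|A|^2+\varrho)|s|^2=h_\pm(s)\pm *d\lambda(s)-(\tfrac12\varrho\mp\rho)|s|^2 .
\]
Combine these two expressions with weights $\chi$ and $1-\chi$, where $0\leq\chi\leq1$ is Lipschitz. By \eqref{eq:NIC}, a stable surface satisfies
\begin{equation}\label{eq:H}
H(s)\coloneqq\int\big(\chi h_+(s)+(1-\chi)h_-(s)\big)-2\int d\chi\wedge\lambda(s)\geq0
\end{equation}
for all compactly supported Lipschitz $s$. This is the only consequence of stability that we use. In $\R^4$, $H(s)=\int|\nabla s|^2-\frac12|A|^2|s|^2$ for every choice of $\chi$.

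\subsection{Twistor lifts}

Let $Z_\pm\to M$ be the bundles of orthogonal complex structures inducing the two orientations. The structure $J_\sigma$ defines a lift $\nu_\sigma\colon\Sigma\to Z_\sigma$. Eells and Salamon \cite{ES} define an almost Hermitian structure on $Z_\sigma$ for which lifts of minimal surfaces are holomorphic. Conversely, an irreducible holomorphic curve not contained in a fibre is the lift of a branched minimal surface. We scale the fibres so that the area element of the lift is $(1+|A_\sigma|^2)\,dA$; the second summand is its vertical area.

Let $E_\sigma\to Z_\sigma$ be the Hermitian line bundle with fibre $\Lambda^2_\C(TM,J)$ at $J$, with its induced connection. Then $\nu_+^*E_+=T\Sigma\otimes N$ and $\nu_-^*E_-=T\Sigma\otimes\overline N$. A normal section $s$ is therefore an $E_\sigma$-valued $(1,0)$-form, and $|d^\nabla s|=|D_\sigma s|\,dA$. For a section $u$ of $\nu_\sigma^*E_\sigma^*$ we write
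\[
\int uD_\sigma s\coloneqq\int u\,d^\nabla s .
\]
This vanishes for all compactly supported $s$ exactly when $u$ is holomorphic.

We use the following consequence of the regularity theorem of De Lellis, Spadaro and Spolaor for two-dimensional semicalibrated currents \cite{DSS}. Its derivation is given in \cite{DW} for closed curves, and is local.

\begin{proposition}\label{prop:DSS}
Let almost Hermitian structures on a manifold converge smoothly, and let $C_k$ be proper holomorphic curves for them, with locally bounded area. A subsequence converges to a locally finite sum of proper irreducible holomorphic curves with positive integer multiplicities. The convergence holds as currents, as varifolds, and locally in Hausdorff distance.
\end{proposition}

Varifold convergence holds because the area of a holomorphic curve is the integral of the fundamental form, so that no mass is lost.

\section{Proof of main result}

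\subsection{The blow-up}

By $\eps$-regularity \cite{CS}, there is $\eps_0>0$ such that total curvature below $\eps_0$ on a small piece gives interior curvature bounds. We may assume that $2\delta<\eps_0$ and that $\delta$ is smaller than the area of a twistor fibre. Let $e(x,r)$ be the left-hand side of \eqref{eq:main}, and let $r(x)\coloneqq\sup\{r:e(x,r)\leq\delta\}$.

If Theorem~\ref{thm:main} fails, there are immersions $f_k\colon\Sigma_k\to M$ and points $x$ over $K$ with $r(x)\leq k^{-2}$. Replace $x$ by $y$ whenever $\operatorname{dist}(f_k(x),f_k(y))\leq kr(x)$ and $r(y)<r(x)/2$. The total displacement is at most $2/k$, and $r(\cdot)$ is bounded below on compact subsets of $\Sigma_k$. So the process stops at some $x_k$.

Rescale so that $r(x_k)=2$, and keep only $\Sigma_k(x_k,k)$. The ambient metrics converge smoothly to the Euclidean one, area ratios are bounded by monotonicity, and
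\begin{equation}\label{eq:pick}
e(y,1)\leq\delta\quad\text{for all $y$ over }B_{k-1},\qquad e(x_k,3)>\delta .
\end{equation}
We take all limits along a fixed nonprincipal ultrafilter, and understand ``large $k$'' accordingly. This lets us treat all sequences of sections at once.

Let $d_k(x,y)$ be the infimum of $\operatorname{diam}f_k(\gamma)$ over paths $\gamma$ from $x$ to $y$. A $d_k$-ball of radius $r$ contains $\Sigma_k(x,r/2)$, and so has area at least $cr^2$. Hence $(\Sigma_k,d_k,x_k)$, with its area measure, converges to a proper metric measure space $(\cX,d,\mu)$. The maps $f_k$ converge to a proper map $f\colon\cX\to\R^4$ with finite fibres.

Two points at distance less than $r$ lie in a continuum of diameter at most $r$, so $\cX$ is connected and locally connected. A connected set has the same diameter as its image. A \emph{standard neighbourhood} is a component of $f^{-1}(B)$, for a ball $B$. Over any smaller ball it is the limit of a union of components of the corresponding part of $\Sigma_k$.

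Let $\cG\subset\cX$ be the open set of points near which $|A|$ is bounded uniformly in $k$. It is a smooth surface, and the convergence is smooth there. Let $\cS\coloneqq\cX\setminus\cG$. If $y\in\cS$, then \eqref{eq:pick} provides a sign $\sigma$ with $\int|A_\sigma|^2\leq\delta$ on the unit piece about $y$. By $\eps$-regularity, $\lim\int|A_{-\sigma}|^2>\delta$ on every neighbourhood of $y$. Therefore $\sigma$ is unique, and
\begin{equation}\label{eq:sep}
\cS=\cS_+\sqcup\cS_-,\qquad d(\cS_+,\cS_-)\geq1 .
\end{equation}
Every point of $\cX_\sigma\coloneqq\cG\cup\cS_\sigma$ has a neighbourhood on which $\int|A_\sigma|^2\leq\delta$.

\subsection{Limits of holomorphic sections}

The device of viewing sections as curves in a total space goes back to Taubes \cite{Taubes}; see also \cite{DW}.

\begin{lemma}\label{lem:sections}
The lifts $\nu_\sigma$ converge locally uniformly on $\cX_\sigma$. Let $U\subset\cX_\sigma$ be open, and let $u_k$ be holomorphic sections of $\nu_\sigma^*E_\sigma^*$ on the corresponding parts of $\Sigma_k$, locally bounded in $L^2$. Then $u_k$ converge locally uniformly to a continuous section $u$ on $U$. Locally, the lifts and the graphs of $u_k$ converge as in Proposition~\ref{prop:DSS}.
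\end{lemma}

\begin{proof}
Proposition~\ref{prop:DSS} applies to the lifts near each point. The limit has vertical area at most $\delta$, so it contains no fibre and is finite over $\R^4$. If the lifts were not equicontinuous, paths of vanishing $d_k$-diameter would converge to a nontrivial continuum in the limit curve over a single point of $\R^4$. This is impossible.

Near a given point the lifts therefore lie in a small ball of $Z_\sigma$, on which the squared distance $\varphi$ from the centre is strictly plurisubharmonic. Since $E_\sigma$ has bounded curvature, $e^{L\varphi}|u_k|^2$ is subharmonic for a fixed large $L$. The mean value inequality on minimal surfaces bounds $u_k$ locally by its $L^2$ norm. The Bochner formula gives
\[
\int\eta^2|\nabla u_k|^2\leq C\int\big(|\nabla\eta|^2+\eta^2(1+|A_\sigma|^2)\big)|u_k|^2 .
\]
Thus the graphs have locally bounded area. They are holomorphic for the almost complex structure that the connection defines on the total space of $E_\sigma^*$. Their limit is bounded, so it contains no fibre of $E^*_\sigma$, and equicontinuity follows as before.
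\end{proof}

We call such a $u$ a \emph{limit section} of sign $\sigma$.

The limits of the lifts project to oriented branched minimal surfaces, locally finite in number. Identifying equal germs, we obtain a Riemann surface $C$ and a proper branched minimal immersion $f\colon C\to\R^4$. Distinct holomorphic germs meet at isolated points. So there is a locally finite set $S\subset\R^4$ such that, on $C^*\coloneqq C\setminus f^{-1}(S)$, the map $f$ is an immersion and both lifts are injective. We will enlarge $S$ twice.

Set $\cX^*\coloneqq\cX\setminus f^{-1}(S)$. Near $y\in\cX^*$ the lifts converge to an integer multiple of a single disc of $C$. This defines a point $\pi(y)\in C^*$ and a degree $\deg y\geq1$, and $\mu$ is area counted with this degree. The degrees of the points near $y$ in a nearby fibre add up to $\deg y$. Consequently the fibre $\pi^{-1}(c)$, counted with degree, is an unordered tuple that depends continuously on $c$. Points of degree one lie in $\cG$, by Allard's theorem \cite{Allard}.

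If $u$ is a limit section on an open set that is proper over a domain of $C^*$, its graph is a holomorphic curve. Hence, in a local holomorphic frame, the polynomial
\begin{equation}\label{eq:poly}
\prod_{\pi(y)=c}\big(w-u(y)\big)^{\deg y}
\end{equation}
has coefficients holomorphic in $c$. They extend across those points of $C\setminus C^*$ near which $u$ is bounded.

Let $C_\sigma$ be the union of the components of $C$ on which $A_\sigma\equiv0$. On any other component, $A_\sigma$ has isolated zeros.

\begin{lemma}\label{lem:curved}
The points $y\in\cS_\sigma\cap\cX^*$ with $\pi(y)\notin C_\sigma$ form a locally finite subset of $\cX$.
\end{lemma}

\begin{proof}
Take $\sigma=+$. Let $W\subset\cX_+$ be a standard neighbourhood over a ball $B$, and let $\Gamma$ be a component of $C\cap f^{-1}(B)$ with $A_+\not\equiv0$. It suffices to show that the points of $W$ over $\Gamma$ have degree one, except over a closed discrete subset of $\Gamma$.

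\smallskip\noindent\emph{Construction of sections.}
With $\chi=1$, \eqref{eq:H} says that $\int|A_+|^2|s|^2\leq\int|D_+s|^2$. By duality there is a conjugate-linear operator $T=T_k$ on $L^2$, of norm at most one, such that
\begin{equation}\label{eq:T}
\int(TF)D_+s=\int|A_+|\langle s,F\rangle
\end{equation}
for all compactly supported $s$. In particular $TF$ is holomorphic off the support of $F$.

The number of points of $W$ in a fibre of $\pi$ is bounded and lower semicontinuous. So there is an embedded disc $\Delta\subset\Gamma\cap C^*$, with $A_+\neq0$ on it, over which $W$ is a disjoint union of discs, each of constant degree. Fix one of them, $\Delta'$, and identify it with $\Delta$. On open subsets of $\Delta'$, limit sections are single-valued and holomorphic.

Let $\Delta_0\subset\Delta'$ be a closed subdisc. Choose a smooth compactly supported normal section $s$ on $\Delta'$ with $D_+s=0$ and $s\neq0$ near $\Delta_0$. Extend $s$ to an ambient vector field, and let $s_k$ be the normal part of this field on the portion of $\Sigma_k$ near $\Delta'$. The only part of $A$ that enters $D_+s_k$ is $A_+$. By varifold convergence of the lifts, $|A_+|$, $s_k$ and $D_+s_k$ converge strongly in $L^2$.

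Apply \eqref{eq:T} with test section $s_k$, and with $F$ the restriction of $s_k$ to the part over $\Delta_0$. We obtain a limit section $u_0$ on $W\setminus\Delta_0$ such that
\begin{equation}\label{eq:flux}
\int_{\Delta'\setminus\Delta_0}u_0D_+s=\int_{\Delta_0}|A_+||s|^2>0 .
\end{equation}
The corresponding integral on each of the other discs over $\Delta$ is zero. By \eqref{eq:flux}, $u_0$ does not extend holomorphically across $\Delta_0$. Repeating this with a disjoint subdisc gives a section $u_1$ that is not proportional to $u_0$ on $\Delta'$.

\smallskip\noindent\emph{The disc $\Delta'$ has degree one.}
On some smaller disc, $u_0\neq0$ and $u_1/u_0$ is a coordinate. After an affine change, the holomorphic functions $\zeta=u_{1,k}/u_{0,k}$ therefore define proper maps $V_k\to\{|\zeta|<3\}$, with $V_k\subset\Sigma_k$. Their degree is the degree of $\Delta'$. Suppose that it is at least two.

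By varifold convergence of the graphs, $|A_+|$ and $|d\zeta|$ lie between two positive constants on an open subset of $V_k\cap\{|\zeta|<1\}$ of area at least $c>0$. Fill half of this set by disjoint discs $B_j$, each mapped by $\zeta$ biholomorphically onto a round disc of radius $\rho_j$. Choose $F_j$ supported in $B_j$ so that
\[
\db(TF_j/u_{0,k})=\mathbf 1_{B_j}\,d\overline\zeta .
\]
The $F_j$ are orthogonal, and $\|F_j\|\leq C\rho_j$. For $F$ supported in $\{|\zeta|<1\}$, the mean value inequality gives $|TF|\leq C\|F\|$ on $O_k\coloneqq V_k\cap\{|\zeta|>2\}$. Applying Bessel's inequality at each point of $O_k$ and integrating, we find
\[
\sum_j\rho_j^{-2}\|TF_j\|^2_{L^2(O_k)}\leq C,\qquad\text{whereas}\qquad\sum_j\rho_j^2\geq c .
\]
So $\|TF_j\|_{L^2(O_k)}\leq C\rho_j^2$ for some $j$.

Off $B_j$, the function $TF_j/(\rho_j^2u_{0,k})$ agrees with a meromorphic function $G_k$ on $V_k$. The only pole of $G_k$ is the centre $y_k$ of $B_j$; it is simple, with residue one. By the maximum principle, the holomorphic function $(\zeta-\zeta(y_k))G_k$ is locally bounded, uniformly in $k$. It equals $1$ at $y_k$, and $0$ at any other point $y_k'$ with $\zeta(y_k')=\zeta(y_k)$. Such a point exists, and $y_k,y_k'$ have the same limit in $\Delta'$. After multiplying by $u_{0,k}$, this contradicts Lemma~\ref{lem:sections}.

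\smallskip\noindent\emph{Conclusion.}
Thus all discs over $\Delta$ have degree one. Perform the construction leading to \eqref{eq:flux} on each of them, with the same $s$ and $\Delta_0$, and add the resulting sections with distinct coefficients. The branches of the sum over $\Delta\setminus\Delta_0$ are pairwise distinct. Hence the discriminant of \eqref{eq:poly} does not vanish identically on the connected surface $\Gamma\setminus\Delta_0$. Away from its zeros, all points have degree one.
\end{proof}

We add to $S$ the images of the points in Lemma~\ref{lem:curved}.

\subsection{The model}

A \emph{model} consists of the following data.
\begin{enumerate}
\item A Riemann surface $X$, possibly disconnected, and a proper branched minimal immersion $f\colon X\to\R^4$ with quadratic area growth.
\item A locally finite set of \emph{marked points}, containing all branch points and partitioned into finite \emph{clusters}. Each cluster has a sign $\sigma$, and its points have the same image under $\nu_\sigma$. A cluster consisting of a single point is a branch point.
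\item A smooth function $\chi\colon X\to[0,1]$ with bounded gradient, equal to $1$ near the positive marked points and to $0$ near the negative ones.
\end{enumerate}

A compactly supported normal section $s$, locally Lipschitz off the marked points, is \emph{admissible} if the following holds at each cluster, where $\sigma$ is its sign. Near each point $\xi$ of the cluster, $D_\sigma s\in L^2$, and as an $E_\sigma$-valued form
\begin{equation}\label{eq:adm}
s=a_\xi\frac{dt}t+O(1)\,dt,\qquad\text{with}\quad\sum_{\xi\text{ in the cluster}}a_\xi=0 .
\end{equation}
Here $t$ is a holomorphic coordinate centred at $\xi$.

Suppose that $f$ has multiplicity $m$ at $\xi$. As a section of $N$, an admissible $s$ may have an arbitrary pole of order at most $m-1$ at $\xi$, holomorphic if $\sigma=+$ and antiholomorphic if $\sigma=-$. Poles of order $m$ are allowed subject to the residue condition. We call $s$ \emph{regular} at $\xi$ if it is a Lipschitz section of $N$ in the coordinate $t$.

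For admissible $s$, \eqref{eq:H} defines $H(s)\in[-\infty,\infty)$. The model is \emph{stable} if $H(s)\geq0$ for all admissible $s$.

\begin{proposition}\label{prop:model}
There is a stable model $X$ which is a branched cover of $C$. It has a cluster of sign $\sigma$ if $\cS_\sigma\neq\emptyset$, and it becomes connected when each cluster is collapsed to a point.
\end{proposition}

\begin{proof}
\emph{Step 1: a common branch locus.}
Define the closed sets
\[
\cY_\sigma\coloneqq\cS_\sigma\cup\overline{\{y\in\pi^{-1}(C_\sigma):d(y,\cS_\sigma)<1/8\}},\qquad\cY\coloneqq\cY_+\cup\cY_- .
\]
Choose a maximal $1/100$-separated set $\{y_\alpha\}\subset\cS$. Let $W_\alpha$ be the standard neighbourhood of $y_\alpha$ over $B_\alpha\coloneqq B_{1/20}(f(y_\alpha))$, and let $\sigma$ be the sign of $y_\alpha$. Consider the vector space of limit sections of sign $\sigma$ defined near $W_\alpha\cap\cY_\sigma$.

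Only finitely many components of $C_\sigma\cap f^{-1}(B_\alpha)$ meet $f^{-1}(\frac12\overline B_\alpha)$. Over each of them, a limit section has a generic number of distinct values, bounded by the degree. Choose $u_\alpha$ maximising the sum of these numbers. Add to $S$ the finitely many points of $\frac12\overline B_\alpha$ over which $u_\alpha$ has fewer values than its generic number.

Let $u$ be another section in the space. For generic $a\in\C$, the section $u_\alpha+au$ has as many generic values as the pair $(u_\alpha,u)$. By maximality, $u$ is a function of $u_\alpha$ on generic fibres. By continuity and removal of singularities, we conclude:
\begin{itemize}
\item[$(*)$] Over $C^*\cap C_\sigma\cap f^{-1}(\frac12B_\alpha)$, the graph of $u_\alpha$ is an unbranched covering, and every $u$ is single-valued and holomorphic on this graph.
\end{itemize}

\emph{Step 2: construction of $X$.}
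Triangulate $C$ so that the image of each face has diameter less than $1/200$, the edges avoid $f^{-1}(S)$, and each face contains at most one point of $f^{-1}(S)$. Call this point the centre of the face; if there is none, choose any interior point as centre.

A path of unordered tuples lifts to a path of ordered tuples \cite[Theorem II.6.2]{Bredon}. So over each edge we may choose continuous lifts to $\cX$ which list every fibre of $\pi$ with its degrees. At each vertex, match their endpoints with a fixed listing of the fibre. This gives a finite covering of the $1$-skeleton, with a continuous map to $\cX$. Over the boundary of each face it is a union of loops. Fill each loop by a disc that covers the face and is branched only over its centre. The result is $X$. Since $X$ and $\mu$ induce the same area measure on $\R^4$, the area growth is quadratic.

For $p\in S$, consider the union of $f^{-1}(p)\subset\cX$ with the preimages under $\pi$ of the closed faces centred over $p$. For any other face, consider its preimage under $\pi$. Call the components of these compact sets \emph{cells}. By path lifting, every cell contains one of the loops. So the cells form a locally finite closed cover of $\cX$, by sets of diameter at most $1/100$. We assign each disc to the cell, over its face, that contains its loop.

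A cell contained in $\cG$ covers a single face without branching. It has exactly one disc, with which we identify it. Any other cell meets exactly one $\cS_\sigma$, by \eqref{eq:sep}. We declare the centres of its discs to be a cluster of sign $\sigma$. This cluster is not a single unbranched point, since Allard's theorem would then put the cell in $\cG$. Intersecting cells have intersecting discs, so the connectedness statement follows from that of $\cX$.

Consider a cell of sign $\sigma$. Over a punctured face not in $C_\sigma$ it lies in $\cG$, by our choice of $S$. There it is a union of punctured discs, which we identify with those of $X$. Altogether, $\cX\setminus\cY$ is identified with an open subset of $X$.

By \eqref{eq:sep} we can choose $\chi$ on $\cX$, smooth with bounded gradient on $\cG$, equal to $1$ within distance $1/4$ of $\cS_+$ and to $0$ within distance $1/4$ of $\cS_-$. It transfers to $X$.

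\smallskip
\emph{Step 3: transfer of sections.}
A cell of sign $\sigma$ lies in some $W_\alpha$, over $\frac12B_\alpha$. Let $u$ be a limit section defined near $W_\alpha\cap\cY_\sigma$. By $(*)$, its values on each loop over $C_\sigma$ extend holomorphically to the corresponding disc of $X$. These extensions list the values of $u$ with their degrees, since they do so on the boundary. On the other discs $u$ transfers directly, and it extends across their centres because it is bounded. Thus $u$ becomes a holomorphic section on the corresponding part of $X$, with the same $L^2$ norm. The sections on adjacent discs agree along the edges.

We claim that $\nu_\sigma$ and $u$ take a single value on the cluster. Remove from the cell the punctured discs that do not lie over $C_\sigma$. Each is attached at one point, so the remainder is connected. By $(*)$, its image under $(\nu_\sigma,u_\alpha,u)$ consists of finitely many points over the centres, together with finitely many disjoint punctured discs, each attached to one of these points. Connectedness leaves only one such point, which proves the claim. In particular $X$ is a model.

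\smallskip
\emph{Step 4: stability.}
Let $s$ be admissible and supported over $B_R$. Let $\theta\colon\cX\to[0,1]$ be smooth on $\cG$, zero near $\cY$, and equal to one where $d(\cdot,\cS)\geq1/4$. We regard it also as a function on $X$. Write
\[
\{\theta<1\}\cap f^{-1}(B_{R+1})=U^+\sqcup U^-,
\]
with $U^\sigma$ the part near $\cS_\sigma$. By smooth convergence on $\cG$, we can transplant $\chi$ and $\theta s$ to $\Sigma_k$. We write $s_k$ for the transplant of $\theta s$, and $U_k^\sigma$ for the corresponding open sets.

The annihilator of the range of $D_\sigma$ on $C_c^\infty(U_k^\sigma)$ consists of the $L^2$ holomorphic sections. Therefore
\begin{equation}\label{eq:dual}
\inf_{\zeta\in C_c^\infty(U_k^\sigma)}\|D_\sigma(s_k+\zeta)\|_{L^2(U_k^\sigma)}=\Big|\int_{U_k^\sigma}u_kD_\sigma s_k\Big|
\end{equation}
for some holomorphic $u_k$ with $\|u_k\|_{L^2(U^\sigma_k)}\leq1$. Transfer the limit $u$ to $X$ by Step 3. The integral in \eqref{eq:dual} involves only the region of smooth convergence, so it tends to $\int_{U^\sigma}uD_\sigma(\theta s)$.

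The form $(1-\theta)us$ has total residue zero on each cluster, by \eqref{eq:adm} and Step 3. Stokes' theorem gives
\[
\Big|\int_{U^\sigma}uD_\sigma(\theta s)\Big|=\Big|\int_{U^\sigma}uD_\sigma s\Big|\leq\|D_\sigma s\|_{L^2(U^\sigma)} .
\]
Apply \eqref{eq:H} to $s_k$ plus almost minimising corrections in \eqref{eq:dual}, and discard the negative curvature terms on $U_k^\pm$. In the limit we obtain $H(s)\geq0$, except that the terms $-|A_\pm|^2|s|^2$ are integrated only over $\{\theta=1\}$. Finally, let $\{\theta=1\}$ increase to $\cX\setminus\cY$. Since $A_\sigma=0$ almost everywhere on the part of $X$ corresponding to $\cY_\sigma$, monotone convergence gives $H(s)\geq0$.
\end{proof}

\subsection{Classification of stable models}

We say that a component of a model \emph{carries} the sign $\sigma$ if it contains a marked point of sign $\sigma$, or if $A_{-\sigma}\not\equiv0$ on it.

\begin{proposition}\label{prop:liouville}
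No component of a stable model carries both signs.
\end{proposition}

We start with some observations. On a stable model, $H$ is a nonnegative Hermitian form, so
\begin{equation}\label{eq:CS}
|H(s,\zeta)|^2\leq H(s)H(\zeta).
\end{equation}
Also $|A_\sigma||s|\in L^2$ near marked points of sign $\sigma$, for every admissible $s$. By Stokes' theorem, $\chi$ may be changed freely away from the points where $s$ is not regular. In particular $H(s)=\int h_\sigma(s)$ if $s$ is regular at all points of sign $-\sigma$. Reversing the ambient orientation exchanges the two signs.

We will also use that a holomorphic function $F$ on a component vanishes if
\begin{equation}\label{eq:mv}
\int\frac{|F|^2}{1+|f|^2}<\infty .
\end{equation}
This follows from the mean value inequality on large balls.

An \emph{inner singularity} of sign $\sigma$ on a component $Y$ is either a branch point $\xi\in Y$ of sign $\sigma$, or a pair of unbranched points $\xi,\xi'\in Y$ in one cluster of sign $\sigma$. If $J_{-\sigma}$ is constant on $Y$, the points of such a pair have the same oriented tangent plane. In a common linear coordinate, \eqref{eq:adm} then allows simple poles at $\xi,\xi'$ with opposite coefficients.

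\begin{lemma}\label{lem:green}
Let $Y$ be a component of a stable model with $A_+\equiv0$. Let $\zeta$ be admissible and supported near a negative cluster, with $D_-\zeta=0$ close to the cluster and with only simple poles on $Y$. Then there is a meromorphic function $\tau$ on $Y$ with the following properties.
\begin{enumerate}
\item At a pole of $\zeta$ where $f$ has multiplicity $m$, $\tau$ has a pole of order exactly $m+1$. Opposite poles of $\zeta$ at an unbranched pair give opposite leading coefficients.
\item Outside any neighbourhood of these poles, $\tau\in L^2$.
\item $\tau$ is holomorphic at positive marked points, and takes equal values at points of $Y$ in the same positive cluster.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $J_+$ is constant, $E_+$ is trivial on $Y$. Let $q$ be admissible, supported in $Y$, and regular at negative points. Then $H(q)=\|D_+q\|^2$. By \eqref{eq:CS} and duality, there is $w\in L^2(Y)$ with $H(q,\zeta)=\int wD_+q$ for all such $q$.

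If $q$ vanishes near the negative points, we also have $H(q,\zeta)=\int\langle D_+q,D_+\zeta\rangle=\int\tau_0D_+q$. Here $\tau_0$ has compact support and, at a pole of $\zeta$, it has the form $ct^{-m-1}(1+O(|t|))$ with $c\neq0$. Thus $\tau\coloneqq\tau_0-w$ is holomorphic off the marked points, and satisfies (1) and (2). Testing with sections that have poles at positive points gives (3).
\end{proof}

Note that a holomorphic function which is $L^2$ near a point of multiplicity $m$ has a pole of order at most $m-1$ there.

\begin{proof}[Proof of Proposition~\ref{prop:liouville}]
Let $Y$ be a component.

\smallskip
\emph{Step 1: $A_+\equiv0$ or $A_-\equiv0$ on $Y$.}
This is Micallef's argument \cite{Micallef}. Summing over an orthonormal basis of $\R^4$, we have $\sum_aH(\eta a^\perp)=2\int|\nabla\eta|^2$. Logarithmic cutoffs and \eqref{eq:CS} give $\nabla^*\nabla a^\perp=\frac12|A|^2a^\perp$. Comparing with the Jacobi equation for $a^\perp$, we see that $s\mapsto\sum_{j,l}(A_{jl}\cdot s)A_{jl}$ is a multiple of the identity. This means $|A_+||A_-|=0$, and the claim follows by analyticity.

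\smallskip
\emph{Step 2: if $A_+\equiv0$ and $A_-\not\equiv0$, then $Y$ has no negative inner singularity.}
Suppose there is one, at $\xi$ or at $\xi,\xi'$. Apply Lemma~\ref{lem:green} with simple poles there. Let $z$ be a $J_+$-linear function that is nonconstant on the tangent line at $\xi$, and set
\begin{equation}\label{eq:p0}
p_0\coloneqq(z-z(\xi))\tau .
\end{equation}
This function has a simple pole at $\xi$, and the opposite pole at $\xi'$ in the case of a pair. Its other poles are at negative branch points, and have order less than the multiplicity. If $\eta_R$ is a standard cutoff between $B_R$ and $B_{2R}$, then $\int|\nabla\eta_R|^2|p_0|^2\to0$.

Let $v_1,v_2$ be the normal parts of a unitary basis of $(\R^4,J_+)$. They satisfy
\[
D_+v_j=0,\qquad\sum|v_j|^2=1,\qquad\sum\langle D_-v_j,v_j\rangle=0,\qquad\sum|D_-v_j|^2=|A_-|^2 .
\]
The poles of $p_0$ have admissible order, so $|A_-||p_0|$ is locally in $L^2$. Hence $\eta_R\overline p_0v_j$ is admissible, and
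\[
\sum_jH(\eta_R\overline p_0v_j)=\int|\nabla\eta_R|^2|p_0|^2\longrightarrow0 .
\]
By \eqref{eq:CS}, $\overline p_0v_j$ solves $\nabla^*\nabla s=\frac12|A|^2s$ away from the marked points. So does $v_j$, and $p_0$ is harmonic there. It follows that $D_+\overline p_0\,D_-v_j=0$. Thus $p_0$ is constant, which is absurd.

\smallskip
\emph{Step 3: if $A\equiv0$, then $Y$ does not have inner singularities of both signs.}
Now $Y$ is a finite branched cover $z\colon Y\to\C$ of a plane, and normal sections are functions. Write $\partial=\partial_z$ and $\db=\partial_{\overline z}$, and use a prime for $\partial$ on meromorphic functions. Suppose that for each sign $\sigma$ there is an inner singularity, $\xi_\sigma$ or $\xi_\sigma,\xi'_\sigma$, and fix these two. In this step we allow nonzero residues in \eqref{eq:adm} only at the chosen pairs, if there are any.

Let $\cP_+$ be the space of admissible functions on $Y$ that are regular at negative points. Let $\cP_-$ consist of the conjugates of the admissible functions that are regular at positive points. For $q\in\cP_+$ and $p\in\cP_-$ we have $H(q)=4\|\db q\|^2$ and $H(\overline p)=4\|\db p\|^2$. Inequality \eqref{eq:CS} becomes
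\begin{align}
\Big|\int\db q\,\partial p\Big|&\leq\|\db q\|\,\|\db p\|&&\text{if $q=0$ near the negative points},\label{eq:one}\\
\Big|\int\partial q\,\db p\Big|&\leq\|\db q\|\,\|\db p\|&&\text{if $p=0$ near the positive points}.\label{eq:two}
\end{align}

Let $\cA$ be the space of meromorphic functions $p$ on $Y$ such that:
\begin{itemize}
\item $p$ has only the poles allowed in $\cP_-$;
\item $p/z$ is square integrable outside a compact set;
\item $p(\xi_+)=p(\xi_+')$, if the positive singularity is a pair.
\end{itemize}
The function $p_0$ from \eqref{eq:p0}, formed at $\xi_-$, belongs to $\cA$. For $p\in\cA$, apply \eqref{eq:one} to $\eta_Rp$ and to $q$ with a pole at a positive point or pair. Letting $R\to\infty$, we find that
\begin{equation}\label{eq:crit}
p'\text{ is holomorphic at positive points, and }p'(\xi_+)=p'(\xi_+')\text{ for a pair}.
\end{equation}

For $a\in\C$ with no marked point above it, let $\mathcal V_a$ be the space of restrictions to $z^{-1}(a)$ of elements of $\cA$. We claim that
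\begin{equation}\label{eq:flat}
p'|_{z^{-1}(a)}\in\mathcal V_a\qquad\text{for every }p\in\cA .
\end{equation}
Set $\tau\coloneqq p/(z-a)$. Modifying $\chi$ on a compact set, choose $\psi$ with bounded gradient, equal to $1$ near $z^{-1}(a)$ and near the positive points, and to $0$ near the negative points. Let $\varphi$ be a cutoff equal to $1$ near $z^{-1}(a)$, supported in $\{\psi=1\}$ and away from the marked points.

Let $q\in\cP_+$. By \eqref{eq:crit}, the form $(\psi-\varphi)\tau'q\,dz$ has total residue zero. Hence
\[
\int\db\varphi\,\tau'q=\int(\psi-\varphi)\tau'\,\db q+\int\db\psi\,\tau'q .
\]
Since $\int\db\psi\,\partial(\tau q)=\int\partial\psi\,\db(\tau q)$, this can be rewritten as
\begin{equation}\label{eq:three}
\int\db\varphi\,\tau'q=\int(\psi-\varphi)\tau'\,\db q+\int\tau\,\partial\psi\,\db q+\int\db\big((1-\psi)\tau\big)\,\partial q .
\end{equation}
The function $\tau$ is square integrable outside a compact set. So $\tau\nabla\psi\in L^2$, and $(\psi-\varphi)\tau'\in L^2$ by Caccioppoli's inequality. For the last term in \eqref{eq:three}, apply \eqref{eq:two} to $\eta_R(1-\psi)\tau$ and let $R\to\infty$. Altogether,
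\[
\Big|\int\db\varphi\,\tau'q\Big|\leq C\|\db q\|\qquad\text{for all }q\in\cP_+ .
\]
By duality there is $w\in L^2(Y)$ with $\db w=\tau'\db\varphi$ off the marked points. As in Lemma~\ref{lem:green}, $w$ is holomorphic at positive points and has equal values on the positive pair. Therefore
\[
\widetilde p\coloneqq\tau+(z-a)(\varphi\tau'-w)\in\cA .
\]
Near $z^{-1}(a)$ we have $\widetilde p=p'-(z-a)w$, which proves \eqref{eq:flat}.

Choose $p_1,\dots,p_l\in\cA$ whose restrictions form a basis of a space $\mathcal V_a$ of maximal dimension. They do so for all $a$ outside a discrete set. On the complement of this set, \eqref{eq:flat} says that $\mathcal V$ is a parallel subbundle of the flat bundle of functions on the fibres of $z$.

We next show that there are two distinct sheets on which all elements of $\cA$ agree. Let $b\coloneqq z(\xi_+)$. Monodromy around $b$ preserves $\mathcal V$ and has finite order. There are two cases.
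\begin{itemize}
\item Suppose that $\xi_+$ is a branch point, with $z-b=t^m$, and that some element of $\mathcal V$ is nonconstant on the $m$ sheets at $\xi_+$. Then $\mathcal V$ contains an eigenvector $v$ of monodromy, with eigenvalue different from $1$, that is nonzero on these sheets. For a suitable $0<\vartheta<1$, the function $g\coloneqq(z-b)^\vartheta v$ is single-valued near $z^{-1}(b)$. At $\xi_+$ it equals $ct^j$, with $c\neq0$ and $0<j<m$.
\item Suppose that $\xi_+,\xi_+'$ is a pair, and that some element of $\mathcal V$ differs on its two sheets. Averaging over monodromy gives an invariant $v$ with the same property. Set $g\coloneqq(z-b)v$.
\end{itemize}
In either case $g$ is holomorphic near $z^{-1}(b)$, vanishes on this fibre, and violates \eqref{eq:crit}.

By Cramer's rule, $g=\sum c_j(z)p_j$ with $c_j$ meromorphic at $b$. Let $r_j$ be the sum of the principal part and the constant term of $c_j$, and set $p\coloneqq\sum r_j(z)p_j$. The $r_j$ are bounded at infinity and have poles only at $b$. Near $z^{-1}(b)$ we have
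\[
p=g+(z-b)\sum\widetilde c_j(z)p_j
\]
with $\widetilde c_j$ holomorphic. Thus $p\in\cA$, and $p$ still violates \eqref{eq:crit}. This contradiction provides the two sheets.

Since $Y$ is connected, analytic continuation shows that \emph{every} sheet has a distinct companion on which all elements of $\cA$ agree with it. But $p_0$ behaves like $c/t$ at $\xi_-$, and like $-c/t$ at $\xi_-'$ in the case of a pair. It is bounded near all other points of that fibre. So it separates a sheet at $\xi_-$ from all the others, a contradiction.

\smallskip
\emph{Step 4: a component carrying both signs is a plane, covered once.}
By Steps 1--3, after possibly exchanging signs, $A_+\equiv0$ and $Y$ has no negative inner singularity. Since $Y$ carries the negative sign, it contains a negative marked point $\xi$. This point is unbranched, and its cluster contains a point outside $Y$. Take $\zeta$ with poles at these two points. Lemma~\ref{lem:green} gives a function $\tau$ on $Y$, square integrable at infinity, whose only pole is a double pole at $\xi$.

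Let $w$ be a complex affine function whose zero set is the tangent line at $\xi$. Then $w\tau$ is holomorphic and satisfies \eqref{eq:mv}, so it vanishes. Hence $Y$ covers a plane, with some degree $n$. The product $P(z)$ of the values of $\tau$ on the fibres is a nonzero meromorphic function, with at most one pole, of order at most two. Moreover $|P|^{2/n}$ is integrable at infinity, so $P$ vanishes there to order at least $n+1$. Thus $n+1\leq2$.

\smallskip
\emph{Step 5: conclusion.}
Suppose that a plane $Y$ contains marked points $\xi_\pm$ of both signs. Choose $\xi_\pm'\neq\xi_\pm$ in their clusters. These points lie on components $Y_\pm\neq Y$. Let $\zeta$ be admissible and supported near $\xi_-,\xi_-'$, with nonzero residues there and $D_-\zeta=0$ close to them.

Assume first that $Y_+\neq Y_-$. By Step 4, either $Y_+$ is a plane or it carries only the positive sign. In both cases $A_+\equiv0$ on $Y_+$, and all its branch points are positive. By \eqref{eq:mv} it has no nonzero $L^2$ holomorphic function. Hence $D_+$ has dense range on the admissible sections over $Y_+$ that have zero residues and are regular at negative points.

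We can therefore extend $\eta_R/(z-z(\xi_+))$ from $Y$ to an admissible section $s_R$ on $Y\cup Y_+$, with the required residue at $\xi'_+$ and with $H(s_R)=\|D_+s_R\|^2\to0$. For large $R$, Cauchy's formula gives
\[
H(s_R,\zeta)=4\int_Y\partial s_R\,\db\overline\zeta=\frac{c}{(z(\xi_-)-z(\xi_+))^2},\qquad c\neq0 .
\]
This contradicts \eqref{eq:CS}.

If $Y_+=Y_-$, this component carries both signs and is a plane. It shares $J_+$, $J_-$ and a point with $Y$, so it is another copy of the same oriented plane. Take $s_R=\pm\eta_R/(z-z(\xi_+))$ on the two copies. The poles of $\zeta$ are also opposite, so the two contributions to $H(s_R,\zeta)$ add up. This gives the same contradiction.
\end{proof}

\subsection{The estimate and its consequences}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X$ be the model of Proposition~\ref{prop:model}. All components meeting a given cluster carry its sign. By Proposition~\ref{prop:liouville} and connectedness, at most one sign is carried on all of $X$; say the negative sign is not. Then $\cS_-=\emptyset$ and $A_+\equiv0$ on $C$.

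Thus $\cX=\cX_+$, and the lifts $\nu_+$ converge locally, as varifolds, to curves of zero vertical area. Since $\Sigma_k(x_k,3)$ has bounded $d_k$-diameter,
\[
\int_{\Sigma_k(x_k,3)}|A_+|^2\longrightarrow0 ,
\]
which contradicts \eqref{eq:pick}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cal}]
Suppose the statement fails for pieces $\Sigma_k(x_k,r_k)$ with $r_k\to0$. By Theorem~\ref{thm:main}, along a subsequence $\int_{\Sigma_k(x_k,2r_k)}|A_\sigma|^2\to0$ for a fixed $\sigma$. Rescale by $r_k^{-1}$ and apply Proposition~\ref{prop:DSS} to the lifts. The limit has zero vertical area, so $J_\sigma$ is constant on each of its irreducible components. Only finitely many of these meet the preimage of $\overline B_1$. Since $\Sigma_k(x_k,r_k)$ is connected, Hausdorff convergence shows that $J_\sigma$ converges uniformly on it to a single constant structure. The K\"ahler form of that structure satisfies the required inequality for large $k$.
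\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cpt}]
Call a point bad if, for each ball centred at it, the surfaces are unstable in that ball for large $k$. Disjoint balls give independent negative directions, so there are at most $I$ bad points. At any other point $p$, Theorem~\ref{thm:main} gives $r>0$ such that every component over $B_r(p)$ has a lift of bounded area. By monotonicity, boundedly many of these components meet $B_{r/2}(p)$. Apply Proposition~\ref{prop:DSS} to their lifts and project to $M$. Vertical components contribute no area, and the others project to branched minimal surfaces.
\end{proof}

\end{document}
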